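\documentclass{amsart}

\usepackage{amssymb, amsmath, amsthm}

\def\zz{{\bf Z}}
\def\qq{{\bf Q}}
\def\rr{{\bf R}}
\def\ff{{\bf F}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Unrealizable Alexander Modules of 2--Knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Alexander module, 2--knot, Farber--Levine pairing, twist spin}


\begin{abstract} The conditions of Kervaire, Farber and Levine do not characterize the Alexander modules of $n$--knots for any $n \ge 2$. The module $\zz[t,t^{-1}]/\langle 3, (t+1)^m \rangle$ satisfies the conditions for a 2--knot whenever $m$ is odd, but it occurs if and only if $m$ is a power of 3. The modules of exponent 2 that are summands of finite modules of 2--knots are classified. Some of the excluded modules do occur as the torsion submodules of infinite modules of 2--knots. One consequence is a ribbon obstruction for invertible classical knots that depends only on the Alexander module.
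\end{abstract}

\maketitle

\section{Introduction}

The Alexander modules of a knot $S^n \subset S^{n+2}$ are the homology groups $A_1, \ldots, A_n$ of the infinite cyclic cover of its exterior, regarded as modules over $\Lambda = \zz[t,t^{-1}]$. By the module of a 2--knot we mean $A_1$, which determines $A_2$. A {\it pairing} on a finite $\Lambda$--module $T$ is a nonsingular symmetric bilinear form $T \times T \to \qq/\zz$ for which $t$ is an isometry. A finitely generated $\Lambda$--module is {\it admissible} if $t-1$ acts invertibly on it and its $\zz$--torsion submodule, which is then finite, carries a pairing. The module of every 2--knot is admissible. We show that the converse is false, and in two settings we find the missing condition exactly.

\begin{theorem}\label{three} Let $A$ be a finite $\Lambda$--module annihilated by $3$ and by a power of $t+1$. Then $A$ is the module of a 2--knot if and only if it is a direct sum of modules $\Lambda/\langle 3, (t+1)^m\rangle$ with each $m$ a power of $3$. On the other hand, $\Lambda/\langle 3, (t+1)^m\rangle$ is admissible for every odd $m$.
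\end{theorem}

\begin{theorem}\label{two} Let $A$ be a finite $\Lambda$--module with $2A = 0$ on which $t-1$ is invertible. Write $A = \bigoplus_i \Lambda/\langle 2, f_i^{m_i}\rangle$, with each $f_i$ irreducible modulo $2$. Then $A$ is a direct summand of a finite module of a 2--knot if and only if each $m_i$ is a power of $2$.
\end{theorem}

For instance, the admissible module $\Lambda/\langle 2, (t^2+t+1)^3\rangle$, which has 64 elements, belongs to no 2--knot. Example~\ref{allp} provides such modules at every prime.

Kervaire~\cite{ke} found the first conditions on knot modules, and Farber~\cite{fa} and Levine~\cite{le1} discovered the pairing. In \cite{le1} Levine characterized the sequences $A_1, \ldots, A_n$ that occur, under the one assumption that $A_1$ has no $\zz$--torsion. In particular, every $\zz$--torsion free admissible module comes from a 2--knot. The realization problem for torsion in $A_1$ was left open. Twist spinning supplies many examples with torsion \cite{le2}, and \cite{hi} surveys the related work on 2--knot groups. We know of no earlier example of an admissible module that fails to occur.

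Our starting point is the work of Livingston~\cite{lv} on deficiency. He replaced neighborhoods of circles in the 4--sphere with exteriors of the 2--twist spin of the trefoil, producing summands $\Lambda/\langle 3, t^d+1\rangle$, and he extracted information invisible to ordinary homology by following a finite cover with an infinite cyclic one. The first idea is used here. Theorem~\ref{three} says that his construction already yields every 2--knot module of the type in question. To prove that there are no others we ask whether the deck transformation of the infinite cyclic cover can lift to certain finite $p$--group covers of it.

The obstruction depends only on homotopy type, so it also applies to Levine's problem in the remaining dimensions.

\begin{theorem}\label{hdim} For every $n \ge 3$ there is a sequence of finite modules $A_1, \ldots, A_n$ that satisfies Levine's conditions but is not the sequence of Alexander modules of an $n$--knot.
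\end{theorem}

The new restriction is not a restriction on the pairing alone. Once a torsion free part is allowed, a large class of pairings is realized, including some on modules excluded by Theorem~\ref{two}.

\begin{theorem}\label{pair} Let $b$ be a pairing on a finite module $T$, and suppose that $t^q - 1$ is invertible on $T$ for every prime power $q$. Then $(T,b)$ is the $\zz$--torsion submodule, with its Farber--Levine pairing, of the module of a fibered 2--knot.
\end{theorem}

Section~\ref{ribbon} contains an application to classical knots. We do not obtain a characterization of all modules of 2--knots; what remains is described in Section~\ref{open}.

\vskip.1in
\noindent{\bf Notation and Conventions} The knots we construct are smooth and lie in the standard sphere. The nonexistence results hold for all locally flat knots. A bar denotes the involution $t \mapsto t^{-1}$. The $d$th cyclotomic polynomial is $\Phi_d$, and $\nu_d = 1 + t + \cdots + t^{d-1}$. For a prime $p$, an algebraic closure of $\ff_p$ is denoted $k$, and $A[p]$ is the kernel of multiplication by $p$ on $A$. The number $1$ counts as a power of $p$.

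\section{Iterated Covers and Jordan Blocks}\label{cover}

In this section $X$ is a connected complex with a surjection $\pi_1(X) \to \zz$. The associated cover is $\tilde{X}$, its fundamental group is $G$, and $A_q = H_q(\tilde{X})$. We assume that $A_1$ and $A_2$ are finitely generated over $\Lambda$ and that $t-1$ is invertible on both. Conjugation by a suitable element of $\pi_1(X)$ gives an automorphism $\alpha$ of $G$ that induces $t$ on homology.

The argument rests on the classical relation between the Bockstein and the $p$--fold Massey power, due to Kraines~\cite{kr}; for $p=2$ this is the formula $Sq^1 x = x^2$. As in Dwyer's work~\cite{dw}, Massey products are treated as obstructions to lifting homomorphisms to nilpotent groups. The use of cohomology operations to rule out an action on a homology group is familiar from Carlsson's solution of Steenrod's problem~\cite{ca}.

\subsection{Eigenvalues}

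Fix a prime $p$. The modules $A_1/pA_1$, $A_2/pA_2$ and $A_1[p]$ are finitely generated torsion modules over $\ff_p[t,t^{-1}]$, and so they are finite. Let $\Sigma \subset k$ be the set of eigenvalues of $t$ on $A_1/pA_1 \oplus A_2/pA_2$. By Nakayama's lemma, a maximal ideal in the support of $A_1[p]$ lies in the support of $A_1/pA_1$. The Bockstein sequence
\begin{equation}\label{bock}
0 \to A_2/pA_2 \to H_2(\tilde{X}, \ff_p) \xrightarrow{\beta} A_1[p] \to 0
\end{equation}
therefore shows that the eigenvalues of $t$ on $H_2(\tilde{X},\ff_p)$ lie in $\Sigma$. The same is true of its quotient $H_2(G,\ff_p)$, through which $\beta$ factors.

\subsection{Nilpotent Covers of the Infinite Cyclic Cover}

Let $W$ be a finite dimensional $k$--vector space with an automorphism $t$ whose only eigenvalue is $\lambda$. Let $x \mapsto [x]$ be an additive map $A_1 \to W$ commuting with $t$. In the truncated tensor algebra
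$$k \oplus W \oplus W^{\otimes 2} \oplus \cdots \oplus W^{\otimes j}$$
the elements with constant term $1$ form a group $U_j$, on which $t$ acts diagonally. There are central extensions
\begin{equation}\label{ext}
0 \to W^{\otimes j} \to U_j \to U_{j-1} \to 1.
\end{equation}
Call a homomorphism $\psi: G \to U_j$ {\it equivariant} if $t \circ \psi = \psi \circ \alpha$. The map $\psi_1(g) = 1 + [g]$ is an example.

Given $\psi_{j-1}: G \to U_{j-1}$, the pullback of (\ref{ext}) has a class
$$c_j \in H^2(G, W^{\otimes j}) = \Hom_{\ff_p}(H_2(G,\ff_p), W^{\otimes j}).$$
It vanishes exactly when $\psi_{j-1}$ lifts to $U_j$. If $\psi_{j-1}$ is equivariant, then $\alpha$ and $t$ together define an automorphism of the pullback, and so $c_j$ commutes with $t$.

\begin{lemma}\label{lift} If $\lambda^j \notin \Sigma$ for $2 \le j \le p-1$, then $\psi_1$ lifts to an equivariant homomorphism $\psi_{p-1}: G \to U_{p-1}$.
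\end{lemma}

\begin{proof} Suppose that $2 \le j \le p-1$ and that an equivariant lift $\psi_{j-1}$ has been found. Let $V$ be either $H_1(G,\ff_p)$ or $H_2(G,\ff_p)$. The only eigenvalue of $t$ on $W^{\otimes j}$ is $\lambda^j$, which is not an eigenvalue on $V$. Hence the operator $h \mapsto t h - h t$ is invertible on
$$\Hom_{\ff_p}(V, W^{\otimes j}) = \Hom_k(V \otimes k, W^{\otimes j}).$$

Taking $V = H_2(G,\ff_p)$ gives $c_j = 0$, so there is a lift $\psi: G \to U_j$. The homomorphisms $t \circ \psi$ and $\psi \circ \alpha$ agree in $U_{j-1}$, so their difference is a homomorphism $\delta: H_1(G,\ff_p) \to W^{\otimes j}$. Taking $V = H_1(G,\ff_p)$, solve $th - ht = -\delta$. Then $\psi_j = \psi + h$ is an equivariant lift.
\end{proof}

\subsection{The Obstruction in Degree $p$}

The next class, $c_p$, detects the Bockstein.

\begin{lemma}\label{power} Let $\psi_{p-1}$ be a lift of $\psi_1$ and let $\epsilon: W \to k$ be linear. For every $\zeta \in H_2(G,\ff_p)$,
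$$\epsilon^{\otimes p}(c_p(\zeta)) = \pm \, \epsilon([\beta \zeta])^p.$$
\end{lemma}

\begin{proof} Let $C_j$ be the group of elements of $k[z]/\langle z^{j+1}\rangle$ with constant term $1$. The assignment $w \mapsto \epsilon(w)z$ extends to a map of algebras. It carries (\ref{ext}), for $j = p$, to
$$0 \to k \to C_p \to C_{p-1} \to 1,$$
and on the kernels it is $\epsilon^{\otimes p}$. These last groups are abelian. Thus $\epsilon^{\otimes p} \circ c_p$ is pulled back to $G$ from an extension of abelian groups
$$0 \to k \to E \to A_1 \to 0.$$

The class of such an extension lies in $\Ext_\zz(A_1,k) = \Hom(A_1[p],k)$, where it is the map sending $x$ to the $p$th power of a lift of $x$ to $E$. By the universal coefficient theorem, its image in $\Hom(H_2(G,\ff_p),k)$ is, up to sign, the composite of this map with $\beta$. A lift of $x$ has image $1 + \epsilon([x])z + \cdots$ in $C_p$. In characteristic $p$ the $p$th power of that element is $1 + \epsilon([x])^p z^p$.
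\end{proof}

\subsection{The Size of a Jordan Block}

\begin{theorem}\label{bigthm} Let $f \in \ff_p[t]$ be irreducible, with a root $\lambda \ne 0$, and suppose that $\Lambda/\langle p, f^m\rangle$ is a direct summand of $A_1$, where $m \ge 1$. Assume that
\begin{enumerate}
\item[(a)] $\lambda$ is not an eigenvalue of $t$ on $A_2/pA_2$, and
\item[(b)] $\lambda^j \notin \Sigma$ for $2 \le j \le p-1$.
\end{enumerate}
Then $m$ is a power of $p$.
\end{theorem}

Condition (b) is empty when $p = 2$.

\begin{proof} Set $W = k[t]/\langle (t-\lambda)^m\rangle$, and let $\epsilon: W \to k$ be evaluation at $\lambda$. Let $x$ be a generator of the given summand. Define $[\ \cdot\ ]: A_1 \to W$ by projecting to that summand and sending $x$ to $1$. Lemma~\ref{lift} provides an equivariant $\psi_{p-1}$, and hence a map $c_p$ that is $\ff_p$--linear and commutes with $t$.

By (a) and (\ref{bock}), $\beta$ is an isomorphism on $f$--primary parts. Since $x \in A_1[p]$ and $f(t)^m x = 0$, there is a class in $H_2(\tilde{X},\ff_p)$ that maps to $x$ and is annihilated by $f(t)^m$. Let $\zeta$ be its image in $H_2(G,\ff_p)$.

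Identify $W^{\otimes p}$ with the local ring
$$R = k[t_1, \ldots, t_p]/\langle (t_1-\lambda)^m, \ldots, (t_p-\lambda)^m\rangle.$$
Then $t$ acts as multiplication by $t_1 \cdots t_p$, and $\epsilon^{\otimes p}$ is the map to the residue field. According to Lemma~\ref{power}, $c_p(\zeta)$ is a unit of $R$. It is annihilated by $f(t)^m$, so
$$f(t_1 \cdots t_p)^m = 0 \quad \mbox{in } R.$$

Substitute $t_1 = \lambda + y_1$, $t_2 = \lambda + y_2$, and $t_i = \lambda$ for $i > 2$. This maps $R$ to the graded ring $k[y_1,y_2]/\langle y_1^m, y_2^m\rangle$. The Galois conjugate $\lambda^p$ is a simple root of $f$, so $f(t_1 \cdots t_p)$ becomes
$$f'(\lambda^p)\lambda^{p-1}(y_1+y_2) + \mbox{terms of higher degree},$$
with nonzero leading coefficient. The part of degree $m$ in its $m$th power must vanish. That is, $(y_1+y_2)^m \in \langle y_1^m, y_2^m\rangle$, and so $p$ divides $\binom{m}{i}$ for $0 < i < m$. This happens only if $m$ is a power of $p$.
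\end{proof}

For a 2--knot, duality gives $\overline{A}_2 \cong \Ext^1_\Lambda(A_1,\Lambda)$, and this vanishes if $A_1$ is finite \cite{le1}. Thus for a 2--knot with finite module, (a) always holds and (b) concerns $A_1$ alone.

\begin{example}\label{allp} Let $\lambda \in k$ have multiplicative order $p+1$. Its minimal polynomial $f$ is quadratic, with roots $\lambda$ and $\lambda^p = \lambda^{-1}$. The module $B = \Lambda/\langle p, f^m\rangle$ is admissible for all $m \ge 1$, but it is not the module of a 2--knot unless $m$ is a power of $p$.
\end{example}

The second claim follows from Theorem~\ref{bigthm}, since neither root of $f$ is among $\lambda^2, \ldots, \lambda^{p-1}$. For the first, $B$ is a local ring with involution in which $1-t$ is a unit, and $s = (1-t)^{-1}$ satisfies $s + \bar{s} = 1$. The unique minimal ideal of $B$ is generated by $\sigma = (t^{-1}f)^{m-1}$, and $\bar{\sigma} = \sigma$. Choose a linear map $e_0: B \to \ff_p$ with $e_0(\sigma) \ne 0$, and put $e(x) = e_0(x + \bar{x})$. The form
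$$b(x,y) = e(x\bar{y})/p \in \qq/\zz$$
is symmetric and $t$--invariant. Its radical is an ideal on which $e$ vanishes. Since $e(s\sigma) = e_0(\sigma) \ne 0$, the radical is zero.

\begin{example}\label{odd} For odd $m$ the module $\Lambda/\langle 3, (t+1)^m\rangle$ is admissible. The argument just given applies with $\sigma = (t+2+t^{-1})^{(m-1)/2}$.
\end{example}

\section{Building blocks for modules with torsion}\label{blocks}

Two classical constructions are needed. The first is the surgery description of knots, due to Levine~\cite{le0} and Rolfsen~\cite{ro}. Let $H$ be a Hermitian matrix over $\Lambda$ with $H(1) = I$. There is a framed link in the complement of the unknot in $S^3$, each component null homologous there, whose equivariant linking matrix is $H$ and which is a $+1$--framed unlink in $S^3$. Surgery turns the unknot into a knot $J_H \subset S^3$ whose module is presented by $H$. The $n$--fold cyclic branched cover $M_n(J_H)$ is given by surgery on the lifted link, with linking matrix $H$ modulo $t^n-1$.

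The second is Zeeman's theorem~\cite{ze}. The $n$--twist spin of a knot $J$ is a fibered 2--knot. Its fiber is the punctured manifold $M_n(J)$ and its monodromy is the deck transformation. In particular, the 2--twist spin of the trefoil has module $\Lambda/\langle 3, t+1\rangle$. The corresponding examples at the prime 2 are the following.

\begin{theorem}\label{nu} For every odd $d > 1$, the module $\Lambda/\langle 2, \nu_d\rangle$ belongs to a 2--knot.
\end{theorem}

\begin{proof} Choose integers $r$ and $l$, with $r$ odd and positive, such that $2r + ld = 1$. The polynomial
$$\Delta = 2\,t^{-(r-1)/2}\nu_r + l\,t^{-(d-1)/2}\nu_d$$
is symmetric and has $\Delta(1) = 1$. The $d$--twist spin of $J_\Delta$ has module $\Lambda/\langle \Delta, t^d-1\rangle$. Modulo $t^d-1$ we have $\Delta\nu_d = \Delta(1)\nu_d = \nu_d$. The ideal is therefore $\langle \Delta, \nu_d\rangle = \langle 2\nu_r, \nu_d\rangle$. Finally, $\nu_r$ is a unit modulo $\nu_d$ because $r$ and $d$ are coprime.
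\end{proof}

Longer Jordan blocks come from the circle replacement used in \cite{lv}. In this setting it is a satellite construction, of the kind studied by Kanenobu~\cite{ka}.

\begin{theorem}\label{sat} If $\Lambda/\langle p, g\rangle$ is the module of a 2--knot $K$, then so is $\Lambda/\langle p, g^d\rangle$ for every power $d$ of $p$.
\end{theorem}

\begin{proof} In the exterior of an unknotted 2--sphere choose a circle of winding number $d$. Remove its tubular neighborhood and glue in the exterior $E$ of $K$. The circle is unknotted in $S^4$, with exterior $S^2 \times D^2$, so for the appropriate gluing the ambient manifold is again $S^4$. The unknot has become a new 2--knot.

The infinite cyclic cover of its exterior is built from $\rr \times B^3$ by deleting neighborhoods of $d$ lines, which leaves a simply connected space, and attaching $d$ copies of the infinite cyclic cover of $E$ along copies of $\rr \times S^2$. The deck transformation permutes these copies cyclically, and its $d$th power is the deck transformation of each. The new module is thus $\Lambda/\langle p, g(t^d)\rangle$, and $g(t^d) \equiv g(t)^d$ modulo $p$.
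\end{proof}

\section{Classifying the Modules}

We can now prove Theorems~\ref{three} and \ref{two}. Recall that the module of a connected sum is the direct sum of the modules of the summands.

Let $A$ be as in Theorem~\ref{three}. Since $\ff_3[t,t^{-1}]$ is a principal ideal domain, $A$ is a direct sum of modules $\Lambda/\langle 3, (t+1)^m\rangle$. Suppose that it is the module of a 2--knot. Then $\Sigma \subset \{-1\}$, and for $\lambda = -1$ we have $\lambda^2 \notin \Sigma$. By Theorem~\ref{bigthm} each $m$ is a power of 3. Conversely, Theorem~\ref{sat} applied to the 2--twist spin of the trefoil realizes each summand for which $m$ is a power of 3. Together with Example~\ref{odd}, this proves Theorem~\ref{three}.

Now let $A$ be as in Theorem~\ref{two}. If $A$ is a summand of a finite module of a 2--knot, then so is each $\Lambda/\langle 2, f_i^{m_i}\rangle$. Theorem~\ref{bigthm} applies with no further hypothesis, and $m_i$ is a power of 2.

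For the converse, the roots of $f_i$ have some odd order $d_i$, and $d_i > 1$ because $t-1$ is invertible on $A$. Modulo 2 the polynomial $\nu_{d_i}$ is squarefree and divisible by $f_i$. By the Chinese remainder theorem, $\Lambda/\langle 2, f_i^{m_i}\rangle$ is a summand of $\Lambda/\langle 2, \nu_{d_i}^{m_i}\rangle$. When $m_i$ is a power of 2, this finite module belongs to a 2--knot by Theorems~\ref{nu} and \ref{sat}. The connected sum of these knots completes the proof of Theorem~\ref{two}.

If each $\nu_{d_i}$ is irreducible modulo 2, the construction realizes $A$ itself. For example, $\Lambda/\langle 2, (t^2+t+1)^m\rangle$ is the module of a 2--knot if and only if $m$ is a power of 2.

\section{Higher Dimensional Knots}

Write $T_q$ for the $\zz$--torsion submodule of $A_q$, write $F_q = A_q/T_q$, and set $T_0 = 0$. Levine's conditions \cite{le1} require each $A_q$ to be finitely generated, with $t-1$ invertible, and
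$$\overline{F}_q \cong \Ext^1_\Lambda(F_{n+1-q},\Lambda), \qquad \overline{T}_q \cong \Ext^2_\Lambda(T_{n-q},\Lambda).$$
In addition, the self-dual module in the middle dimension must carry a suitable form. That requirement is empty when the module is zero.

\vskip.1in
\noindent{\bf Theorem~\ref{hdim}.} {\sl For every $n \ge 3$ there is a sequence of finite modules $A_1, \ldots, A_n$ that satisfies Levine's conditions but is not the sequence of Alexander modules of an $n$--knot.}

\begin{proof} Let $f = t^3+t+1$ and $g = t^3+t^2+1 = t^3\bar{f}$. These are distinct irreducible polynomials modulo 2. Put
$$A_1 = \Lambda/\langle 2, f^3\rangle, \qquad A_{n-1} = \Lambda/\langle 2, g^3\rangle,$$
and let the other modules be zero. The Koszul resolution shows that $\Ext^2_\Lambda(A_q,\Lambda) \cong A_q$ for each of the two, and they are conjugate to one another. Hence Levine's conditions hold. A root of $f$ is not an eigenvalue on $A_2/2A_2$, whether $n = 3$ or $n > 3$. If the sequence came from a knot, Theorem~\ref{bigthm} would make $3$ a power of $2$.
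\end{proof}

\section{Pairings that Do Occur}

This section proves Theorem~\ref{pair}. The plan is to express $(T,b)$ as the discriminant form of a lattice with an isometry of finite order, and then to convert the lattice into a branched cover.

Let $\mathfrak{m} = \langle p, f\rangle$ be a maximal ideal in the support of $T$, and let $e$ be the order of a root of $f$. Then $e$ is prime to $p$, and by hypothesis it has at least two prime divisors. The polynomials $\Phi_{ep^j}$, $j \ge 1$, all lie in $\mathfrak{m}$. It follows that $T$ is annihilated by a product $\Phi$ of distinct cyclotomic polynomials $\Phi_d$, each $d$ having at least three prime divisors. Put $\mathcal{O} = \Lambda/\langle \Phi\rangle$. Since $\Phi(1) = 1$, the element $s = (1-t)^{-1}$ lies in $\mathcal{O}$, and $s + \bar{s} = 1$.

A {\it lattice} will mean a finitely generated $\mathcal{O}$--module $Q$, free over $\zz$, with a nondegenerate symmetric integral form $(\ ,\ )$ for which $t$ is an isometry. Its {\it discriminant} $\partial Q = Q^\#/Q$ carries a pairing; here $Q^\#$ is the dual of $Q$ in $Q \otimes \qq$. If $S \subset \partial Q$ is a submodule on which the pairing vanishes, the preimage of $S$ in $Q^\#$ is a lattice with discriminant $S^\perp/S$. The next two lemmas follow the usual pattern of Witt group calculations, as in \cite{st}.

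\begin{lemma}\label{simple} Every pairing on a simple $\mathcal{O}$--module $C$ is the discriminant of a lattice.
\end{lemma}

\begin{proof} We have $C = \zz[\zeta_d]/\mathfrak{P}$ for some factor $\Phi_d$ of $\Phi$ and some prime ideal $\mathfrak{P}$, and the existence of a pairing forces $\overline{\mathfrak{P}} = \mathfrak{P}$. Since $d$ has at least three prime divisors, the field $L = \qq(\zeta_d)$ is unramified over its real subfield $L_0$ at every finite prime. Thus $\mathfrak{P}$ is inert over $L_0$, and the involution on the field $C$ is nontrivial. If $p$ is the characteristic of $C$, its pairings are the forms $\Tr(cx\bar{y})/p$ with $c = \bar{c} \ne 0$. They are all isometric, because the norm map of finite fields is onto. It is therefore enough to find a lattice whose discriminant is isomorphic to $C$ as a module.

Let $\mathfrak{D}$ be the different of $L$ over $\qq$. The local norm residue symbols for $L/L_0$ of an element $a \in L_0^\times$ can be prescribed at the nonsplit places, provided that almost all are trivial and their product is $1$ \cite[\S 71]{om}. At an inert prime the symbol is the parity of the valuation of $a$, and a real place can be used to correct the product. So $a$ can be chosen to make the valuation of $a\mathfrak{D}\mathfrak{P}^{-1}$ even at every inert prime. This ideal is invariant under conjugation, and hence equals $(\mathfrak{a}\bar{\mathfrak{a}})^{-1}$ for a fractional ideal $\mathfrak{a}$. For the form $\Tr_{L/\qq}(ax\bar{y})$ the dual of $\mathfrak{a}$ is $(a\mathfrak{D}\bar{\mathfrak{a}})^{-1} = \mathfrak{P}^{-1}\mathfrak{a}$. Thus $\mathfrak{a}$ is a lattice with discriminant $C$.
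\end{proof}

\begin{lemma}\label{lattice} There is a lattice $Q$ with $\partial Q \cong (T,b)$.
\end{lemma}

\begin{proof} Choose a finitely generated free $\mathcal{O}$--module $M$ and a surjection $M \to T$, with kernel $Q_0$. Since $M$ is free, the $t$--invariant form $b(sx,y)$ lifts to a $t$--invariant bilinear form $M \times M \to \qq$. The sum of that form and its transpose is a symmetric invariant lift of $b$. After adding a large multiple of a positive definite invariant integral form, we may assume the lift is nondegenerate. Then $Q_0$ is a lattice and $M \subset Q_0^\#$. The pairing on $\partial Q_0$ restricts to the nonsingular pairing $b$ on $M/Q_0 = T$, so there is an orthogonal splitting $\partial Q_0 = T \oplus T'$.

Enlarging $Q_0$ along a maximal isotropic submodule of $T'$, we may assume that $T'$ has no nonzero isotropic submodule. Every simple submodule of $T'$ is then nonsingular, so $T'$ is an orthogonal sum of simple modules. Lemma~\ref{simple} gives a lattice $Q_1$ with $\partial Q_1 = -T'$. Now enlarge $Q_0 \oplus Q_1$ along the diagonal of $T' \oplus -T'$.
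\end{proof}

\begin{proof}[Proof of Theorem~\ref{pair}] Let $Q$ be as in Lemma~\ref{lattice}. Choose $n$ so that $\Phi$ divides $t^n-1$, and put $\Lambda_n = \Lambda/\langle t^n-1\rangle$. Invariant symmetric integral forms on $\Lambda_n^r$ correspond to Hermitian matrices over $\Lambda_n$. The matrix of a form has entries $\sum_{l=0}^{n-1} (e_i, t^l e_j)\,t^l$, where the $e_i$ are the basis vectors.

Choose a surjection $\Lambda_n^r \to Q$ and let $H_0$ be the matrix of the form pulled back from $Q$. Since $\nu_n$ annihilates $Q$, we have $H_0(1) = 0$. If $n$ is even, then $(x, t^{n/2}x) = 2(sx, t^{n/2}x)$ for $x \in Q$, so the coefficient of $t^{n/2}$ in each diagonal entry is even. Consequently $H_0$ lifts to a Hermitian matrix over $\Lambda$, which we also call $H_0$.

Factor $t^n-1 = \Psi\Theta$, where $\Psi$ is the product of the $\Phi_q$ for which $q$ is a prime power dividing $n$, including $q = 1$. Multiplying $\Theta$ by a power of $t$ gives a symmetric polynomial $\Theta_0$ with $\Theta_0(1) = 1$. Multiplication by $\Theta_0$ on $\Lambda_n$ has kernel $\Psi\Lambda_n$ and torsion free cokernel. The $1 \times 1$ matrix $\Theta_0$ therefore induces a unimodular form on $P = \Lambda/\langle \Psi\rangle$.

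Set $H = H_0 + \Theta_0 I$, so that $H(1) = I$. The form it defines on $\Lambda_n^r$ is pulled back from $Q \oplus P^r$. Two cyclotomic polynomials generate the unit ideal unless the ratio of their indices is a power of a prime, so $\langle \Phi, \Psi\rangle = \Lambda$. Hence $\Lambda_n^r \to Q \oplus P^r$ is onto. In other words, the linking matrix of the surgery description of $M_n(J_H)$, taken modulo its radical, is $Q \oplus P^r$. The linking form on the torsion of $H_1(M_n(J_H))$ is then, up to sign, the discriminant form of $Q \oplus P^r$, which is $(T,b)$.

The Farber--Levine pairing of a fibered 2--knot is, up to sign, the linking form of its closed fiber \cite{fa,le1}. The hypothesis is unchanged when $b$ is replaced by $-b$ or $t$ by $t^{-1}$, so such conventions can be absorbed at the outset. The $n$--twist spin of $J_H$ is the required knot.
\end{proof}

\begin{example} Let $C = \Lambda/\langle 2, (t^4+t+1)^3\rangle$, and give $T = C \oplus \Hom(C,\qq/\zz)$ the hyperbolic pairing, with $t$ acting contragrediently on the second summand. All eigenvalues of $t$ have order 15. Thus $T$ is the torsion submodule of the module of a fibered 2--knot. By Theorem~\ref{two} it is not a summand of any finite module of a 2--knot.
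\end{example}

\section{Invertible Knots that Cannot Be Ribbon}\label{ribbon}

Two ribbon disks for one classical knot form a 2--knot, so Theorem~\ref{two} restricts the ways in which a knot can be ribbon. Set
$$F = t^{-3}(t^2+t+1)^3 + 2t - 28.$$
Then $F(1) = 1$, and $F\bar{F}$ is a knot polynomial satisfying the Fox--Milnor condition. Sakai's construction~\cite{sa} supplies invertible knots with module $\Lambda/\langle F\bar{F}\rangle$.

\begin{theorem} No invertible knot in $S^3$ with Alexander module $\Lambda/\langle F\bar{F}\rangle$ is ribbon.
\end{theorem}

\begin{proof} Let $J$ be such a knot, with module $A$, and suppose that $D$ is a ribbon disk for $J$. The module of $D$ is a quotient of $A$ and has a square presentation matrix, so it is $\Lambda/\langle g\rangle$ for some $g$. By \cite{fm}, $g\bar{g} = F\bar{F}$ up to units. The polynomial
$$t^3F = (t^2+t+1)^3 + 2(t^4 - 14t^3)$$
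is irreducible by Sch\"onemann's criterion at the prime 2. Hence $g$ is $F$ or $\bar{F}$, up to units.

An inversion of $J$ extends over the 4--ball and carries $D$ to a second ribbon disk $D'$ for $J$. It induces a conjugate linear automorphism of $A$. The kernels of the maps from $A$ to the modules of $D$ and $D'$ are therefore $gA$ and $\bar{g}A$. By the Mayer--Vietoris sequence, the 2--knot $D \cup -D'$ has module
$$\Lambda/\langle F, \bar{F}\rangle = \Lambda/\langle F, 2(t - t^{-1})\rangle.$$
This is finite, since the two generators of the ideal have no common factor. Its localization at $\langle 2, t^2+t+1\rangle$ is a direct summand. There $t - t^{-1}$ is a unit, so the summand is $\Lambda/\langle 2, (t^2+t+1)^3\rangle$, contrary to Theorem~\ref{two}.
\end{proof}

Park and Powell~\cite{pp} found a ribbon obstruction of a related kind, computed from triple linking numbers of curves on a Seifert surface. Here the symmetry and the module are the only data required.

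\section{Open problems}\label{open}

The modules of 2--knots are still not classified. For odd $p$ we do not know what happens when hypothesis (b) of Theorem~\ref{bigthm} fails, and we have not treated summands of exponent $p^2$ or higher. Nor do we know whether every admissible module that passes the test of Theorem~\ref{two} is itself the module of a 2--knot, or whether any of the knots of Section~\ref{ribbon} is slice.

Theorem~\ref{pair} suggests that all such obstructions disappear once a torsion free part is permitted.

\begin{conjecture} Every pairing on a finite $\Lambda$--module on which $t-1$ is invertible is the Farber--Levine pairing of a 2--knot.
\end{conjecture}

The cases not covered here are those in which $t$ has an eigenvalue of prime power order.

\end{document}
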